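\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\so}{\mathfrak{so}}
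\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\nilp}{nilp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\DR}{DR}

\title{Nagai's conjecture and the Hodge theory of Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Nagai's conjecture on the monodromy of degenerations for all compact hyper-K\"ahler manifolds with $b_2\ge 7$, in every dimension and for every deformation type. Equivalently, the perverse--Hodge numbers of such a manifold span an octahedron. The proof is a vanishing theorem for Lagrangian fibrations with arbitrary singular fibers. It also shows that the Donagi--Markman cubic of a very general such fibration is smooth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathcal X\to\Delta$ be a degeneration of compact irreducible hyper-K\"ahler manifolds of dimension $2n$ with unipotent monodromy, and let $X$ be a smooth fiber. Write $N_d$ for the logarithm of the monodromy on $H^d(X,\bQ)$, and $\nilp(N_d)$ for the largest $m$ with $N_d^m\neq0$. The degeneration has type I, II or III according as $\nilp(N_2)$ is $0$, $1$ or $2$.

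\begin{conjecture}[Nagai \cite{Nag}]\label{nagai}
For all $k\le n$, one has $\nilp(N_{2k})=k\cdot\nilp(N_2)$.
\end{conjecture}

Types I and III are settled \cite{KLSV,Sol}. In type II, the conjecture was known for the four known deformation types \cite{GKLR}, in degrees $2n-2$ and $2n$ \cite{HM}, and in dimension at most $8$; see \cite{Mau}. We prove it under a condition on the second Betti number alone, which every known hyper-K\"ahler manifold satisfies.

\begin{theorem}\label{main}
Nagai's conjecture holds if $b_2(X)\ge7$. Moreover, in type II one then has $\nilp(N_d)\le\lfloor d/2\rfloor$ in every degree $d$.
\end{theorem}

We deduce this from a result on Lagrangian fibrations $f\colon X\to B=\bP^n$. Write the decomposition theorem as
\begin{equation}\label{dec}
Rf_*\bQ_X\simeq\bigoplus_{k=0}^{2n}\cP_k[-k],
\end{equation}
where $\cP_k[n]$ is perverse, so that $\cP_k$ is generically $R^kf_*\bQ$. The group $H^j(B,\cP_k)$ is a pure Hodge structure of weight $j+k$. Its \emph{level} is the largest value of $|p-q|$ among its Hodge types $(p,q)$.

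\begin{theorem}\label{level}
Let $f\colon X\to\bP^n$ be a Lagrangian fibration of a projective hyper-K\"ahler manifold with $b_2\ge7$. Then $H^j(\bP^n,\cP_k)$ has level at most $2\min(j,k)$.
\end{theorem}

No assumption is made on the singular fibers. The bound can be restated using the Looijenga--Lunts--Verbitsky (LLV) algebra $\so(b_2+2)$, which acts on $H^*(X,\bC)$ \cite{LL,Ver}.

\begin{corollary}\label{octa}
Let $X$ be a compact hyper-K\"ahler manifold of dimension $2n$ with $b_2\ge7$. Every highest weight $(\mu_0,\mu_1,\dots)$ of the LLV algebra on $H^*(X,\bC)$ satisfies
\[\mu_0+\mu_1+\mu_2\le n.\]
In particular, the convex hull of the non-zero perverse--Hodge numbers of $X$ is an octahedron, as conjectured in \cite{Mau}.
\end{corollary}

The best previous general bound on this convex hull was a rhombic dodecahedron \cite{Sch}. The equivalence between Nagai's conjecture, the bound on the level and the bound on the weights is due to Green--Kim--Laza--Robles and Huybrechts--Mauri \cite{GKLR,HM}.

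\begin{remark}
A projective degeneration of type II has $b_2\ge5$. For projective degenerations, Conjecture~\ref{nagai} therefore remains open only for $b_2=5$ and $b_2=6$. We do not treat these two values; see Remark~\ref{small}.

Theorem~\ref{main} and Corollary~\ref{octa} use two theorems from recent preprints, recalled in Section~\ref{end}: the SYZ conjecture \cite{EM,OAIsyz} and the fact that the base of a Lagrangian fibration is $\bP^n$ \cite{OAIbase,Kim}. They serve only to produce a fibration. Theorem~\ref{level} is independent of them.
\end{remark}

\subsection*{Idea of the proof of Theorem \ref{level}}
We deform $f$ to a very general fibration and cut $B$ into strata. Let $Z$ be a stratum of codimension $c$. The abelian parts of the fibers over $Z$ form a variation of Hodge structure $V$. The ample class polarizes it, as in the theorem of Ancona and Fr\u a\c til\u a \cite{AF}. As in Ng\^o's support theorem \cite{Ngo,dCKS}, the local cohomology of $Rf_*\bQ$ along $Z$ is free over $\Lambda^\bullet V$.

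Following Nori \cite{Nor}, we kill the high Hodge pieces of the cohomology of $Z$ by showing that a Higgs complex is exact in a range. This complex is given by exterior multiplication by a cubic form $C$ on the tangent space of $Z$. For $Z$ open, $C$ is the cubic of Donagi and Markman \cite{DM}. A computation with a Laplacian shows that the range of exactness is large when the singular locus of $C$ is small.

It remains to bound this singular locus on every stratum. A symplectic argument and a theorem of Ax--Schanuel type do so, up to an error given by the constant factors of $V$. Mumford--Tate groups and the Ax--Schanuel theorem were brought to the study of Lagrangian fibrations by van Geemen--Voisin \cite{vGV} and Bakker \cite{Bak}; see also \cite{Var}. Finally, the negativity of $\Omega^1_{\bP^n}$ shows that the relevant constant factors have dimension at most $2c$. This is exactly the error that a stratum of codimension $c$ can absorb.

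\subsection*{Organization of the paper}
Section~\ref{abelian} studies the abelian part of the fibers and the local cohomology along a stratum. Constant factors are bounded in Section~\ref{constant}, and the singular locus of the cubic in Section~\ref{cubic}. Section~\ref{vanishing} contains the vanishing theorem on one stratum. The results stated above are proved in Section~\ref{end}.

\section{The abelian part of the fibers}\label{abelian}

In Sections \ref{abelian}--\ref{vanishing}, $X$ is a projective hyper-K\"ahler manifold of dimension $2n$, with symplectic form $\sigma$ and ample class $\eta$, and $f\colon X\to B=\bP^n$ is a Lagrangian fibration. We put $R^1=R^1f_*\bQ$. We denote by $\sT\subset H^2(X,\bQ)$ the smallest Hodge substructure containing $\sigma$; it is simple. Mixed Hodge structures on cohomology with coefficients are those of Saito \cite{Sai}.

We use two theorems of Matsushita. First, $f$ is flat and every irreducible component of a fiber is Lagrangian \cite{Mat00}. Second, $\Omega^1_B\simeq R^1f_*\cO_X$, the isomorphism sending a $1$-form to the contraction of its Hamiltonian vector field with $\eta$ \cite{Mat05}. Thus for $U\subset B$ open in the classical topology, a class $x\in H^1(f^{-1}U,\bQ)$ defines a holomorphic $1$-form $\alpha(x)$ on $U$.

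\begin{lemma}\label{neg}
\begin{enumerate}
\item If $U$ is connected and $x$ vanishes on one fiber over $U$, then it vanishes on all of them.
\item If $\nu\colon\Gamma\to B$ is a non-constant map from a smooth connected projective curve, then $H^0(\Gamma,\nu^*R^1)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of $\alpha(x)$ at $b$ determines the image of $x$ in $\gr_F^0H^1(X_b,\bC)$. The space $H^1(X_b,\bR)$ injects into this quotient, because its Hodge types are $(0,0)$, $(1,0)$ and $(0,1)$. So $x$ vanishes on $X_b$ if $\alpha(x)$ vanishes at $b$.

In (1), $x$ vanishes over a non-empty open set, so $\alpha(x)=0$. In (2), a section of $\nu^*R^1$ gives a holomorphic section of $\nu^*\Omega^1_B$. This section is zero since $\Omega^1_B\subset\cO(-1)^{n+1}$.
\end{proof}

For $x,y\in H^1(X_b,\bQ)$, let $\psi(x,y)$ be the integral of $xy\eta^{n-1}$ over the fundamental cycle of the fiber $X_b$. By flatness, $\psi$ is compatible with specialization. It is the counterpart in cohomology of the polarization of \cite{AF}.

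\begin{lemma}\label{pol}
The form $\psi$ has kernel $W_0H^1(X_b)$ and polarizes $\gr^W_1H^1(X_b)$. If these spaces have dimensions $t$ and $2a$, then $t\le n-a$.
\end{lemma}

\begin{proof}
The space $W_0$ is the kernel of the pullback to the resolutions of the components of $X_b$. On each resolution, $\eta$ is represented by a semipositive form which is positive on a dense open set. The first claim follows from the Hodge--Riemann relations. By Lemma~\ref{neg}, $H^1(X_b)$ embeds in the symplectic space $H^1$ of a nearby smooth fiber, where it is orthogonal to $W_0$. Hence $t+(t+2a)\le2n$.
\end{proof}

By a \emph{stratum} we mean a smooth irreducible locally closed subvariety $i\colon Z\hookrightarrow B$ over which $f$ is topologically locally trivial. Statements about a stratum are understood to hold after replacing it by any sufficiently small dense Zariski open subset. In particular, the constructible sheaves below are local systems on $Z$. We put
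\[V=\gr_1^W(R^1|_Z),\qquad 2a=\operatorname{rk}V,\qquad t=\operatorname{rk}W_0(R^1|_Z),\qquad \delta=n-a,\qquad c=n-\dim Z.\]
The associated algebraic flat bundle is also denoted by $V$.

\begin{proposition}\label{form}
There are a morphism of mixed Hodge structures $\varphi\colon\sT\to H^1(Z,V)$ and an algebraic $\nabla$-closed form $\sigma_Z\in\Gamma(Z,\Omega_Z^1\otimes F^1V)$ representing $\varphi(\sigma)$, with the following properties.
\begin{enumerate}
\item The map $\sigma_Z\colon T_bZ\to F^1V_b$ is injective for all $b\in Z$. In particular $\delta\le c$.
\item Let $Y\to Z$ be a morphism from a smooth variety and $V'$ a direct summand of the variation $V|_Y$. If the component of $\sigma_Z|_Y$ in $V'$ is non-zero, then so is its class in $H^1(Y,V'_\bC)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g\colon\widetilde X\to Z$ be the disjoint union of resolutions of the components of $f^{-1}(Z)$. We may assume that $g$ is smooth and resolves the components of every fiber. Then $V$ is a direct summand of $R^1g_*\bQ$.

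The form $\sigma$ vanishes on the fibers of $g$. Contracting it with lifts of tangent vectors of $Z$ gives a closed form $\sigma_Z$ with values in $g_*\Omega^1_{\widetilde X/Z}$. This form represents the image of $\sigma$ in $H^1(Z,R^1g_*\bC)$ under the Leray spectral sequence. If $\sigma_Z(v)=0$, then a lift of $v$ at a general point of a fiber is orthogonal to a Lagrangian tangent space. So it lies in that space, and $v=0$.

Next we prove (2) for any summand $V'$ of $R^1g_*\bQ|_Y$. We may assume that $Y$ is a curve and that the family has semistable reduction over its completion $\overline Y$. As $\sigma$ is regular on the completed family, the component of $\sigma_Z$ is a section of $\Omega^1_{\overline Y}(\log)\otimes F^1\overline{V'}$, where $\overline{V'}$ is the canonical extension. The space of such sections is $F^2H^1(Y,V'_\bC)$, by \cite{Zuc}. This gives (2).

Finally, $\gr_2^WH^2(X_b)$ injects into $H^2(\widetilde X_b)$, where $\sigma$ vanishes. As $\sT$ is simple of weight $2$, it maps to zero in $H^2(X_b)$. So the Leray map $\sT\to H^1(Z,R^1g_*\bQ)$ factors through $H^1(Z,R^1)$, hence through $H^1(Z,V)$. This defines $\varphi$. By (2) applied to a complement of $V$, the form $\sigma_Z$ takes values in $V$.
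\end{proof}

The freeness in the next statement goes back to Ng\^o \cite{Ngo}, and was established for arbitrary Lagrangian fibrations in \cite{dCKS}. We give the argument because we need to keep track of Hodge types.

\begin{proposition}\label{free}
The variation $\cH^r(i^!\cP_k)$ has a finite filtration with graded pieces of the form $\Lambda^lV\otimes K$, where $K$ is a pure polarizable variation such that
\begin{equation}\label{local}
\gr_F^pK\ne0\quad\Longrightarrow\quad 2p+4c-2\delta\le3r+k-l.
\end{equation}
\end{proposition}

\begin{proof}
The stalk of $\cH^d(i^!Rf_*\bQ)$ at $b\in Z$ is $H_{2n+2c-d}(X_b)(-n-c)$. Since $X_b$ is projective of dimension $n$, the group $H^m(X_b)$ vanishes for $m>2n$ and its Hodge types $(p',q')$ satisfy $p'\ge m-n$ \cite[III, 8.2.4]{Del}. Therefore
\begin{equation}\label{basic}
\gr^p_F\cH^r(i^!\cP_k)\ne0\quad\Longrightarrow\quad r+k\ge2c\quad\text{and}\quad p\le r+k-c.
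\end{equation}

Fix $r$ and put $M=\bigoplus_k\cH^r(i^!\cP_k)$. Let $U$ be a small neighborhood of $b$ in $B$. A class $y\in H^1(X_b,\bQ)=H^1(f^{-1}U,\bQ)$ gives a map $Rf_*\bQ\to Rf_*\bQ[1]$ over $U$, hence maps $\cP_k\to\cP_{k+1}$ on perverse cohomology. This makes $M$ a graded module over $\Lambda^\bullet R^1|_Z$. The action is induced by the cap product on $H_*(X_b)$, so it is a morphism of variations of mixed Hodge structure.

Now let $x\in H^1(f^{-1}U,\bQ)$. On a smooth fiber, $x$ is the contraction of $\eta$ with a class $\lambda\in H_1$, which we may take to be integral after scaling $x$. The Hamiltonian vector field of $\alpha(x)$ is vertical, and on a smooth fiber its real flow at time one is translation by $\lambda$, that is, the identity. So this flow is a circle action on $f^{-1}U$ over $U$. Pulling back by the action and integrating over the circle gives a map $\iota_x\colon Rf_*\bQ\to Rf_*\bQ[-1]$. It satisfies $\iota_xy+y\iota_x=\langle y,\lambda\rangle$, and $\langle y,\lambda\rangle$ is a fixed non-zero multiple of $\psi(x,y)$.

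Filter $M$ by the submodules $(W_0R^1)^mM$, and let $M'$ be a graded piece. It is a $\Lambda^\bullet V$-module. By Lemma~\ref{pol}, the operators $\iota_x$ act on $M'_b$, and for a basis $y_1,\dots,y_{2a}$ of $V_b$ we obtain operators $\iota_j$ with $\iota_jy_{j'}+y_{j'}\iota_j=\delta_{jj'}$. The kernel of $y_1$ then equals its image, and the operators with index at least $2$ descend to $M'_b/y_1M'_b$. By induction, $\dim M'_b=2^{2a}\dim M'_b/V_bM'_b$, so $M'_b$ is free. Write $M'/VM'=\bigoplus_\kappa K_\kappa$ for the grading induced by $k$. The $V$-adic filtration of $M'$ has graded pieces $\Lambda^lV\otimes K_\kappa$, placed in degree $k=\kappa+l$.

Suppose that $\gr_F^pK_\kappa\ne0$. Taking $l=0$ in \eqref{basic} gives
\[r+\kappa\ge2c,\qquad p\le r+\kappa-c.\]
Taking $l=2a$ shows that $\gr_F^{p+a}\cH^r(i^!\cP_{\kappa+2a})\neq0$. By the relative hard Lefschetz isomorphism $\cP_k\simeq\cP_{2n-k}(n-k)$, we get $\gr_F^{p+\delta-\kappa}\cH^r(i^!\cP_{2\delta-\kappa})\ne0$. Hence \eqref{basic} also gives
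\[r+2\delta-\kappa\ge2c,\qquad p\le r+\delta-c.\]
Adding the two displayed lines, we find $r\ge2c-\delta$ and $2p\le2r+\kappa+\delta-2c$. Thus $3r+\kappa-2p\ge4c-2\delta$. It remains to filter each $K_\kappa$ by weights.
\end{proof}

\section{Constant abelian varieties in the fibers}\label{constant}

This section shows that an abelian variety without elliptic factors can be constant only along a subvariety of large codimension. Here we use in an essential way that the base is $\bP^n$.

\begin{proposition}\label{flat}
Let $Z$ be a stratum of codimension $c$ and $S\to Z$ a connected finite \'etale cover. Let $V_0\subset V|_S$ be a constant subvariation of rank $2s$ with no Hodge substructure of rank $2$. Then $s\le2c$.
\end{proposition}

\begin{proof}
Put $D(Z)=a-\dim Z=c-\delta$, which is non-negative by Proposition~\ref{form}. Consider a subvariation $H\subset R^1|_S$ such that $\gr_0^WH$ and $\gr_1^WH$ are constant, of ranks $t(H)$ and $2s(H)$, and such that $\gr_1^WH$ has no Hodge substructure of rank $2$. We claim that
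\begin{equation}\label{claim}
s(H)\le2\bigl(D(Z)+t(H)\bigr).
\end{equation}
This implies the proposition. Indeed $W_0R^1$ has type $(0,0)$, so it becomes constant on a further finite cover. Taking for $H$ the preimage of $V_0$, we get $s\le2(c-\delta+t)\le2c$ by Lemma~\ref{pol}.

We prove \eqref{claim} by induction on $\dim Z$. It is clear if $s(H)=0$. It is also clear if $\dim Z=0$, since then $s(H)\le a=D(Z)$. Assume that we are in neither case. Let $\overline S$ be the normalization of the closure of $Z$ in the function field of $S$, and $\nu\colon\overline S\to B$ the resulting finite map.

Let $S_1$ be a small dense open subset of a divisorial component of $\overline S\setminus S$. It is a finite \'etale cover of a stratum $Z_1$ of dimension $\dim Z-1$. Approach a point $y\in S_1$ along a transversal curve, and let $H_{\lim}\subset R_{\lim}$ be the limit mixed Hodge structures of $H\subset\nu^*R^1$. The specialization map
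\[H^1(X_{\nu(y)},\bQ)\longrightarrow R_{\lim}\]
is a morphism of mixed Hodge structures, and it is injective by Lemma~\ref{neg}(1). The preimages of $H_{\lim}$ form a subvariation $H_1\subset R^1|_{S_1}$. As the graded pieces of $H$ are constant, they are also the graded pieces of $H_{\lim}$. Those of $H_1$ embed in them, so $H_1$ satisfies the same hypotheses as $H$.

There is a component for which $H_1\ne H_{\lim}$. Otherwise, take a general complete intersection curve $\Gamma\subset\overline S$. It is smooth and meets $\overline S\setminus S$ transversally, at general points of divisorial components. So $H$ extends to a locally constant subsheaf of $\nu^*R^1|_\Gamma$. This subsheaf is non-zero with unipotent monodromy, so it has a non-zero global section. This contradicts Lemma~\ref{neg}(2).

Fix such a component and put $m=s(H)-s(H_1)$. Since $W_0R^1$ has finite monodromy, $\gr_1^WR_{\lim}$ has dimension at most $2a$. It contains $\gr_1^WH^1(X_{\nu(y)})$ and $\gr_1^WH_{\lim}$, whose intersection is $\gr_1^WH_1$. Hence $a(Z_1)\le a-m$, that is,
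\[D(Z_1)\le D(Z)+1-m.\]
By induction, $s(H)=s(H_1)+m\le2\bigl(D(Z)+t(H_1)\bigr)+2-m$. If $m=0$, then $t(H_1)\le t(H)-1$ and \eqref{claim} follows. If $m>0$, then $m\ge2$, because $\gr_1^WH$ has no quotient of rank $2$. So \eqref{claim} follows again.
\end{proof}

\section{The cubic form of a stratum}\label{cubic}

Let $Z$ be a stratum and $\theta$ the Higgs field of $V$. For $u,v,w\in T_bZ$, put
\[C_b(u,v,w)=\psi\bigl(\theta_u\sigma_Z(v),\sigma_Z(w)\bigr).\]
This is symmetric in $(v,w)$ because $\psi$ is flat, and in $(u,v)$ because $\nabla\sigma_Z=0$. So $C_b$ is a cubic form, depending algebraically on $b$. We write
\[\Sing C_b=\{v\in T_bZ\mid C_b(v,v,-)=0\},\]
and call a cubic form \emph{smooth} if this cone is $\{0\}$.

\begin{definition}
The fibration $f$ is \emph{generic} if $\dim\sT\ge5$ and the Hodge group of $\sT$ is $\mathrm{SO}(\sT)$.
\end{definition}

The aim of this section is the following estimate.

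\begin{theorem}\label{sing}
Assume that $f$ is generic. For every stratum $Z$ and general $b\in Z$,
\[\dim\Sing C_b\le3c-\delta.\]
In particular, the Donagi--Markman cubic of $f$ is smooth at a general point of $B$.
\end{theorem}

We assume from now on in this section that $f$ is generic. The Tannaka group of polarizable rational Hodge structures is pro-reductive. Its Lie algebra therefore has a unique simple factor $\fs$ mapping isomorphically onto $\so(\sT)$. The Lie algebra $\fs$ acts on every polarizable Hodge structure, compatibly with morphisms and tensor products. Note that $\fs_\bC$ is simple and that $\sT_\bC$ is an irreducible $\fs_\bC$-module.

By the monodromy group of a local system we mean the Zariski closure of the image of the fundamental group. For a polarizable variation of Hodge structure with integral structure, its identity component is semisimple \cite[II, 4.2]{Del}.

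Choose a connected finite \'etale cover $S\to Z$ on which $V$ has connected monodromy group. Decompose $V|_S$ as an orthogonal sum of simple subvariations.

\begin{lemma}\label{trivial}
Let $V'$ be one of these summands and $y\in S$ a very general point. Then $V'_y$ is a simple Hodge structure. If $V'$ is not constant, then $\fs$ acts trivially on $V'_y$.
\end{lemma}

\begin{proof}
By \cite{And}, the Hodge substructures of $V'_y$ extend to subvariations, so $V'_y$ is simple. Moreover, the monodromy Lie algebra $\fh$ is an ideal in the Mumford--Tate Lie algebra of $V'_y\oplus\sT$. It acts trivially on $\sT$, so the latter Lie algebra is a direct sum $\fs\oplus\fh\oplus\mathfrak m$. Decompose the operator defining the Hodge grading accordingly as $\mu_\fs+\mu_\fh+\mu_{\mathfrak m}$. We have $\mu_\fs\ne0$.

Suppose that $\fs$ acts non-trivially on $V'_y$. Then it has no invariants there. Each irreducible summand of $V'_{y,\bC}$ is a tensor product of representations of the three factors, and $\mu_\fs$ has at least two eigenvalues on the first one. Since the Hodge grading has only two eigenvalues, $\mu_\fh$ is scalar, hence zero, on the second one. So the monodromy preserves the Hodge decomposition and the Hodge metric. Being discrete, it is finite, and $V'$ is constant.
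\end{proof}

\begin{lemma}\label{big}
Let $Y\to S$ be a morphism from a smooth connected variety, and $V'$ a summand of $V|_Y$ with connected monodromy group $H$. Assume that some fiber $V'_y$ is simple with trivial action of $\fs$, and that the component $\sigma'$ of $\sigma_Z|_Y$ in $V'$ is non-zero. Consider the flat bundle
\[E=V'\oplus\cO_Y\,\varepsilon,\qquad\nabla\varepsilon=\sigma'.\]
Then $H$ has no invariants on $V'$, and the monodromy group of $E$ is $H\ltimes V'_{y,\bC}$.
\end{lemma}

\begin{proof}
The component $\varphi'\colon\sT\to W_2H^1(Y,V')$ of $\varphi$ is non-zero by Proposition~\ref{form}(2). Let $A$ be the semisimple algebra of flat endomorphisms of $V'$. By the theorem of the fixed part, it is a Hodge substructure of $\End(V'_y)$, and $\fs$ acts trivially on it.

The set $J=\{e\in A\mid e\varphi'=0\}$ is a left ideal and a Hodge substructure. If $J\neq0$, then its common kernel in $V'_y$ is a proper Hodge substructure, hence zero. As $J$ is generated by an idempotent, this gives $1\in J$, which is absurd. So $e\varphi'\ne0$ for all non-zero $e\in A_\bC$. The map $e\varphi'$ is $\fs$-equivariant, hence injective on $\sT_\bC$. We conclude that
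\begin{equation}\label{nonzero}
e[\sigma']\ne0\ \text{ in }H^1(Y,V'_\bC)\qquad\text{for all non-zero }e\in A_\bC.
\end{equation}

If $H$ had invariants, then $V'$ would be constant, by simplicity. A non-zero $e$ killing $F^1V'$ would contradict \eqref{nonzero}.

The monodromy group of $E$ is an extension of $H$ by an $H$-stable subspace $N\subset V'_{y,\bC}$. The monodromy of $E/N$ factors through the reductive group $H$, so $[\sigma']$ vanishes modulo $N$. If $N$ were a proper subspace, a non-zero $e$ killing $N$ would contradict \eqref{nonzero}.
\end{proof}

The next lemma is a form of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{BCFN}, and the proof is theirs. Let $E$ be an algebraic flat bundle on a smooth connected variety $Y$, with fiber $E_0$ at a base point. Let $P\to Y$ be the bundle of frames $p\colon E_0\xrightarrow{\sim}E_y$, and $\omega=p^{-1}\nabla p$ its connection form. Let $\fg\subset\End(E_0)$ be the Lie algebra of the monodromy group.

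\begin{lemma}\label{AS}
Let $L\subset P$ be a connected locally closed complex submanifold through the identity frame, such that $\omega|_L=0$ and the image of $L$ is Zariski dense in $Y$. Let $\cZ$ be the Zariski closure of $L$. Then $\omega(T_p\cZ)\supset[\fg,\fg]$ for general $p\in\cZ$.
\end{lemma}

\begin{proof}
Let $\cZ^\circ$ be the smooth open subset on which $\fk_p=\omega(T_p\cZ)$ has maximal dimension. For local vector fields $\xi,\xi'$ on it, flatness gives
\[\xi\,\omega(\xi')-\xi'\,\omega(\xi)+[\omega(\xi),\omega(\xi')]=\omega([\xi,\xi']).\]
Taking $\xi\in\ker\omega$ shows that $\fk_p$ is constant along $L\cap\cZ^\circ$. By Zariski density, it is a constant subspace $\fk$. The same equation then shows that $\fk$ is a Lie subalgebra.

The pullback of $E$ to $\cZ^\circ$ is the trivial bundle with connection $d+\omega$, so its monodromy lies in the analytic subgroup with Lie algebra $\fk$. The image of $\pi_1(\cZ^\circ)$ in $\pi_1(Y)$ has finite index. Hence $\fg$ lies in the algebraic hull of $\fk$. By Chevalley's theorem, this hull has derived algebra $[\fk,\fk]\subset\fk$.
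\end{proof}

\begin{proposition}\label{trans}
Let $V'$ be a summand of $V|_S$ such that $V'_y$ is simple with trivial action of $\fs$, and let $\sigma'$ be the corresponding component of $\sigma_Z$. Let $Y_0$ be a germ of complex submanifold of $S$ at $y$. Suppose that a non-zero local flat section $u$ of $V'_\bC$ lies in $F^1$ along $Y_0$. Then $\sigma'|_{Y_0}=0$.
\end{proposition}

\begin{proof}
Suppose not. Let $Y$ be a finite \'etale cover of a resolution of the Zariski closure of $Y_0$, on which $V'$ has connected monodromy group. It contains a point above $y$, so Lemma~\ref{big} applies to it. Lift a small open subset of $Y_0$ to $Y$. The lift, still denoted $Y_0$, is Zariski dense, and we choose the base point in it.

Let $E$ be as in Lemma~\ref{big}. Define a linear form $\lambda$ on $E|_{Y_0}$ by $\lambda|_{V'}=\psi(u,-)$ and $\lambda(\varepsilon)=0$. It kills $F^1V'$, since $F^1$ is isotropic and contains $u$. In particular it kills $\nabla\varepsilon=\sigma'$, so $\lambda$ is flat along $Y_0$.

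Let $L\subset P$ be given by parallel transport along $Y_0$. Denote values at the base point by the index $0$. Every frame $p\in L$ satisfies
\[p^{-1}\varepsilon\in\varepsilon_0+V'_0,\qquad\lambda_0(p^{-1}\varepsilon)=0,\qquad\lambda_0(p^{-1}F^1V')=0.\]
These conditions are algebraic, so they hold on the Zariski closure $\cZ$ of $L$.

For $x\in V'_0$, let $\tau_x\in\End(E_0)$ send $\varepsilon_0$ to $x$ and $V'_0$ to zero. By Lemma~\ref{big}, $\tau_x\in[\fg,\fg]$. By Lemma~\ref{AS}, there is a tangent vector $\xi$ at a general point $p\in\cZ$ with $\omega(\xi)=\tau_x$. Differentiating the second condition along $\xi$ and using the other two, we get
\[0=\lambda_0\bigl(p^{-1}\sigma'(\xi)\bigr)-\lambda_0\bigl(\tau_x\,p^{-1}\varepsilon\bigr)=-\lambda_0(x).\]
This holds for all $x$, so $u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Write $V|_S=V_0\oplus\bigoplus_\beta V_\beta$. Here $V_0$ is the sum of the constant simple summands on which $\fs$ acts non-trivially, and the $V_\beta$ are the other simple summands. Let $2s$ and $2a_\beta$ be the ranks, and $\sigma_\beta$ the components of $\sigma_Z$. Since $\dim\fs>3$, the variation $V_0$ has no Hodge substructure of rank $2$. So $s\le2c$ by Proposition~\ref{flat}. By Lemma~\ref{trivial}, Proposition~\ref{trans} applies to each $V_\beta$ at a very general point of $S$.

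Let $\Sigma$ be an irreducible component of $\{(y,v)\in TS\mid v\in\Sing C_y\}$ which dominates $S$. It suffices to show that $\dim\Sigma\le a+s$. Indeed, the general fiber of $\Sigma\to S$ then has dimension at most $(c-\delta)+s\le3c-\delta$.

Work near a very general point of $\Sigma$, and trivialize $V_\bC$ by flat sections. We obtain a holomorphic map of constant rank
\[\Phi\colon\Sigma\longrightarrow V_{y,\bC},\qquad(y',v)\longmapsto\sigma_Z(v).\]
Let $I$ be the set of those $\beta$ for which the component of $\Phi$ in $V_\beta$ is not identically zero. We may assume that these components do not vanish at our point. Put $a_I=\sum_{\beta\in I}a_\beta$.

On a tangent vector at $(y',v)$ with image $w$ in $T_{y'}S$, the $1$-form $\psi(d\Phi,\Phi)$ takes the value $C_{y'}(w,v,v)=0$. Taking the exterior derivative shows that the image of $\Phi$ is isotropic. The component of $\Phi$ in $V_0$ lies in the constant isotropic subspace $F^1V_0$, of dimension $s$. So the component in $\bigoplus_{\beta\in I}V_\beta$ has isotropic image too, and
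\[\operatorname{rk}\Phi\le a_I+s.\]

Since $\sigma_Z$ is injective, the fiber of $\Phi$ through our point projects isomorphically onto a germ $Y_0\subset S$. For $\beta\in I$, the component of $\Phi$ in $V_\beta$ is a non-zero flat section which lies in $F^1$ along $Y_0$. By Proposition~\ref{trans}, $\sigma_\beta|_{Y_0}=0$. Using the injectivity of $\sigma_Z$ again, we get $\dim Y_0\le a-a_I$. Hence $\dim\Sigma\le a+s$.
\end{proof}

\section{Vanishing on a stratum}\label{vanishing}

We now turn Theorem~\ref{sing} into a statement about cohomology. The link is the following piece of linear algebra.

\begin{lemma}\label{lap}
Let $C$ be a smooth cubic form on a complex vector space $E$ of dimension $N$. View $C\in E^*\otimes E^*\otimes E^*$ as an element $\vartheta$ of $\Lambda^3(E^*\oplus E^*\oplus E^*)$. Then the complex $\bigl(\Lambda^\bullet(E^*\oplus E^*\oplus E^*),\vartheta\wedge-\bigr)$ is exact in all degrees $e<N$.
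\end{lemma}

\begin{proof}
The discriminant of $C$ is non-zero, so the closure of its $\mathrm{SL}(E)$-orbit does not contain $0$. Exactness in a given degree is an open and $\mathrm{SL}(E)$-invariant condition. We may therefore replace $C$ by a vector of minimal norm in this closure. Minimality means, as in \cite{KN}, that in an orthonormal basis
\[\sum_{j,k}C_{ijk}\overline{C}_{ljk}=\lambda\,\delta_{il}\qquad\text{for some }\lambda>0.\]

Let $x_i,y_i,z_i$ be the operators of exterior multiplication by the basis vectors of the three copies of $E^*$, so that $\vartheta=\sum C_{ijk}x_iy_jz_k$. Put $X_{il}=x_ix_l^*$, and define $Y_{jm}$ and $Z_{kr}$ likewise. Since $x_l^*x_i=\delta_{il}-X_{il}$, we have
\begin{align*}
\vartheta\vartheta^*&=\sum C_{ijk}\overline C_{lmr}\,X_{il}Y_{jm}Z_{kr},\\
\vartheta^*\vartheta&=\sum C_{ijk}\overline C_{lmr}\,(\delta_{il}-X_{il})(\delta_{jm}-Y_{jm})(\delta_{kr}-Z_{kr}).
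\end{align*}
In the sum of these two operators, the cubic terms cancel. The constant term is $\lambda N$, and the linear terms add up to $-\lambda e$ in degree $e$. The term in $X$ and $Y$ is $\sum_k\omega_k\omega_k^*$, where $\omega_k=\sum_{i,j}C_{ijk}x_iy_j$, so it is non-negative. The same goes for the other two quadratic terms. Thus $\vartheta\vartheta^*+\vartheta^*\vartheta\ge\lambda(N-e)$, which is positive for $e<N$.
\end{proof}

\begin{proposition}\label{nori}
Assume that $f$ is generic. Let $Z$ be a stratum and $K$ a polarizable variation of Hodge structure on $Z$ with $F^{p_K+1}K=0$. Then
\[F^pH^m(Z,\Lambda^lV\otimes K)=0\qquad\text{if}\quad 2p>3m+l+2p_K+4c-2\delta.\]
\end{proposition}

\begin{proof}
Put $N=\dim Z-(3c-\delta)=a-(4c-2\delta)$. Fix $b\in Z$ and put $H=F^1V_b$. We identify $\gr^0_FV_b$ with $H^*$ using $\psi$, and $\Lambda^hH$ with $\Lambda^{a-h}H^*$. The fiber at $b$ of the Higgs complex of $\Lambda^\bullet V$ then becomes, up to signs, the exterior algebra on $T_b^*Z\oplus H^*\oplus H^*$. Its differential is multiplication by $\theta\in T_b^*Z\otimes H^*\otimes H^*$. The term
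\begin{equation}\label{term}
\Lambda^iT^*_bZ\otimes\Lambda^hH\otimes\Lambda^{l-h}H^*
\end{equation}
has exterior degree $e=i+a+l-2h$.

This complex is exact in degrees $e<N$. There is nothing to prove if $N\le0$. Otherwise, by Theorem~\ref{sing} and Bertini's theorem, $C_b$ is smooth on a general subspace $E\subset T_bZ$ of dimension $N$. The restriction of $\theta$ to $E\oplus\sigma_Z(E)\oplus\sigma_Z(E)$ is $C_b|_E$. Filter the exterior algebra by the powers of the ideal generated by the annihilator of this subspace. The associated graded complex is the tensor product of the complex of Lemma~\ref{lap} with an exterior algebra having zero differential. So it is exact in degrees $e<N$, and so is the original complex.

Let $\DR$ be the holomorphic de Rham complex of $\Lambda^lV\otimes K$, and let $p'\ge p$. Filtering $\gr_F^{p'}\DR$ by the Hodge degree $p''\le p_K$ in $K$ removes the Higgs field of $K$. The terms in cohomological degree $i$ are then the terms \eqref{term} tensored with $\gr_F^{p''}K$, where $i+h+p''=p'$. For $i\le m$, their exterior degree is
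\[e=3i+a+l+2p''-2p'\le3m+a+l+2p_K-2p<N.\]
So $\gr_F^{p'}\DR$ has no cohomology sheaves in degrees $\le m$. The same follows for $F^p\DR$, and hence $\mathbb H^m(Z^{\mathrm{an}},F^p\DR)=0$.

The Hodge filtration on $H^m(Z,\Lambda^lV\otimes K)$ is induced by the filtered logarithmic de Rham complex on a good compactification \cite{Sai}. Restricting to $Z^{\mathrm{an}}$, we see that every class in $F^p$ comes from $\mathbb H^m(Z^{\mathrm{an}},F^p\DR)$, as in \cite{Nor}. So $F^p=0$.
\end{proof}

\section{Proof of the main theorem}\label{end}

We first assemble the strata for a generic fibration. The general case then follows by deformation.

\begin{proposition}\label{generic}
If $f\colon X\to B=\bP^n$ is generic, then $H^j(B,\cP_k)$ has level at most $2j$.
\end{proposition}

\begin{proof}
As the weight is $j+k$, we must show that $F^pH^j(B,\cP_k)=0$ when $2p>3j+k$. By Noetherian induction, $B$ has a filtration by closed subsets whose successive differences are strata satisfying Propositions \ref{free} and~\ref{nori}. The functor $F^p$ is exact on mixed Hodge structures. By the long exact sequences of cohomology with supports, it is enough to show that $F^pH^j(Z,i^!\cP_k)=0$ for each of these strata.

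By Proposition~\ref{free}, this reduces to the vanishing of $F^pH^m(Z,\Lambda^lV\otimes K)$, where $m+r=j$ and $K$ satisfies \eqref{local}. Let $p_K$ be the largest Hodge degree of $K$. Then
\[3m+l+2p_K+4c-2\delta\le3m+3r+k=3j+k<2p,\]
and Proposition~\ref{nori} applies.
\end{proof}

Let $X$ be a compact hyper-K\"ahler manifold with $b_2\geq7$ and Beauville--Bogomolov form $q_X$. The subalgebra $\so(H^2(X,\bC),q_X)$ of the LLV algebra acts on each $H^d(X,\bC)$. This representation depends only on the cohomology ring, so it is invariant under deformation \cite{LL,Ver}. We write its weights as $(w_1,w_2,\dots)$ in the standard coordinates, in which the non-zero weights of $H^2$ are $\pm e_1,\pm e_2,\dots$.

Suppose that $X$ is projective with a Lagrangian fibration $f\colon X\to B=\bP^n$. Let $\ell$ be the pullback of the hyperplane class, and $\ell'$ an isotropic class in the span of $\ell$ and $\eta$ with $q_X(\ell,\ell')\ne0$. Choose the Cartan subalgebra so that $\sigma,\bar\sigma,\ell,\ell'$ have weights $e_1,-e_1,e_2,-e_2$. By \cite{SY} and \cite[proof of Theorem 3.2]{HM}, the $(p,q)$-part of $H^j(B,\cP_k)$ has the same dimension as the subspace of $H^{j+k}(X,\bC)$ on which
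\begin{equation}\label{dict}
w_1=\frac{p-q}2,\qquad w_2=\frac{j-k}2.
\end{equation}

\begin{proposition}\label{weights}
Let $f\colon X\to\bP^n$ be a Lagrangian fibration of a projective hyper-K\"ahler manifold with $b_2\ge7$. Every weight of $H^d(X,\bC)$ satisfies
\begin{equation}\label{ineq}
|w_1|+|w_2|\le d/2.
\end{equation}
\end{proposition}

\begin{proof}
By \cite{Mat16}, the fibration over $\bP^n$ deforms along with all small deformations of $X$ on which $\ell$ remains of type $(1,1)$. Consider those on which $\eta$ also remains of type $(1,1)$. They are projective, and their periods fill an open subset of the period domain of $\langle\ell,\eta\rangle^\perp$. For a very general one, $\sT=\langle\ell,\eta\rangle^\perp$ has dimension $b_2-2\ge5$ and Hodge group $\mathrm{SO}(\sT)$. So we may assume that $f$ is generic.

By Proposition~\ref{generic} and \eqref{dict}, every weight of $H^d$ satisfies $w_1\le j=d/2+w_2$. The set of weights is stable under the Weyl group. As the rank is at least $3$, this group realizes all sign changes of $(w_1,w_2)$.
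\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
By \eqref{dict} and \eqref{ineq}, a Hodge type $(p,q)$ of $H^j(B,\cP_k)$ satisfies $|p-q|\le j+k-|j-k|=2\min(j,k)$.
\end{proof}

To treat an arbitrary $X$, we need the following two theorems.
\begin{itemize}
\item \emph{The SYZ conjecture} (\cite[Theorem 1.2]{EM}, \cite{OAIsyz}). On a compact hyper-K\"ahler manifold, some power of any non-trivial nef line bundle $L$ with $q_X(L)=0$ defines a Lagrangian fibration.
\item \emph{The base theorem} (\cite{OAIbase}; see also \cite{Kim}). The normal base of a Lagrangian fibration of a projective hyper-K\"ahler manifold of dimension $2n$ is $\bP^n$.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{octa}]
By Meyer's theorem, $H^2(X,\mathbb Z)$ contains a primitive isotropic class. Deform $X$ so that this class generates the Picard group. The class or its opposite is then nef, and gives a Lagrangian fibration; see \cite[proof of Corollary 1.3]{EM}. By \cite{Mat16}, the fibration persists on the small deformations preserving the class, and the projective ones are dense among these. On a projective one, the base is $\bP^n$. By Proposition~\ref{weights} and deformation invariance, \eqref{ineq} holds for $X$.

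The weights of the full LLV algebra are $(w_0,w_1,\dots)$, where $w_0=d/2-n$ on $H^d$. So \eqref{ineq} reads $-w_0+|w_1|+|w_2|\le n$. Using the Weyl group once more, we obtain
\[|w_0|+|w_1|+|w_2|\le n\]
for all weights, and in particular for the highest weights. The perverse--Hodge numbers are the multiplicities of the triples $(w_0,w_1,w_2)$. The six vertices of the octahedron occur, since they are conjugate to the weight of $1\in H^0(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite{KLSV,Sol}, we may assume that the degeneration has type II. The operator $N_d$ is the image of $N_2\in\so(H^2)$ under the representation on $H^d$ \cite[Proposition 3.5]{Sol}. Moreover, $N_2$ is of the form $q_X(v_2,-)v_1-q_X(v_1,-)v_2$, where $v_1,v_2$ span an isotropic plane \cite[Section 2]{HM}. So $N_2$ is a root vector for $e_1+e_2$ with respect to a suitable Cartan subalgebra, and $N_d$ raises $w_1+w_2$ by $2$.

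We have just seen that \eqref{ineq} holds for $X$. Thus $w_1+w_2$ lies in $[-d/2,d/2]$ on $H^d$, and $\nilp(N_d)\le\lfloor d/2\rfloor$. For $k\le n$, the injection $\operatorname{Sym}^kH^2\hookrightarrow H^{2k}$ of \cite{Ver} gives the opposite inequality $\nilp(N_{2k})\ge k$.
\end{proof}

\begin{remark}\label{small}
If $b_2=5$ or $6$, the Lie algebra $\so(\sT)$ can act non-trivially on the $H^1$ of an elliptic curve. The variation $V_0$ in the proof of Theorem~\ref{sing} may then have summands of rank $2$. Proposition~\ref{flat} is false for such variations, as isotrivial fibrations show. These two cases therefore need a further argument.
\end{remark}

\end{document}
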